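\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{fact}[prop]{Fact}
\newtheorem{obs}[prop]{Observation}
\numberwithin{equation}{section}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\PP{\mathbb{P}}
\def\cO{\mathcal{O}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{Hypergeometric Curves without Complex Multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Jacobian of $y^n=x^{A}(x-1)^{B}(x-z)^{C}$ has complex multiplication for no value of $z\neq 0,1$, unless the exponents satisfy one of finitely many linear congruences mod $n$ whose coefficients do not depend on $n$. Consequently, for rational parameters outside finitely many families of parallel planes, the Gauss hypergeometric function is transcendental at every algebraic point other than $0$ and $1$. The proof combines a $p$-adic criterion for complex multiplication with the method of Larsen, Norton and Zykoski for finding units mod $n$ with prescribed fractional parts.
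\end{abstract}

\maketitle

\section{Introduction}

At which algebraic points does the hypergeometric function
$$F(a,b;c;z)=\sum_{k\ge0}\frac{(a)_k(b)_k}{(c)_k\,k!}z^k \qquad (a,b,c\in\Q)$$
take an algebraic value?

The question goes back to Siegel, and the answer can be surprising. For example, Beukers and Wolfart \cite{BW} found that $F(\frac1{12},\frac5{12};\frac12;\frac{1323}{1331})=\frac34\sqrt[4]{11}$. Wolfart \cite{Wo} traced such values to complex multiplication (CM) on a factor of the Jacobian of a cyclic cover of the line branched at $0,1,z,\infty$. Cohen and W\"ustholz \cite{CW} reduced their finiteness, for non-arithmetic monodromy and under natural restrictions on the parameters, to a case of the Andr\'e--Oort conjecture. That case was proved by Edixhoven and Yafaev \cite{EY}.

The same curves are a test case for Coleman's conjecture \cite{Co1} that there are finitely many CM Jacobians in each large genus. De Jong and Noot \cite{JN} found infinitely many in the families $y^n=x(x-1)(x-z)$ with $n=5,7$, and Moonen \cite{Mo} classified the families of cyclic covers which give special subvarieties. By the Andr\'e--Oort conjecture for $\mathcal A_g$ \cite{Ts}, each remaining family with four branch points has finitely many fibers with CM Jacobian. Effective finiteness is known for non-compact curves in Hilbert modular varieties \cite{BM}.

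All of these finiteness theorems treat one family at a time and leave the finite set undetermined. We show that it is almost always empty. Call a triple of rational numbers $(r_1,r_2,r_3)$ \emph{$N$-generic} if $m_1r_1+m_2r_2+m_3r_3\notin\Z$ whenever the $m_i$ are integers, not all zero, with $|m_i|\le N$.

\begin{thm}\label{values}
There is an absolute constant $N$ with the following property. If $(a,b,c)$ is $N$-generic, then for every algebraic $z\ne0,1$ and every branch of $F=F(a,b;c;\cdot)$, the numbers $1,F(z),F'(z)$ are linearly independent over $\overline\Q$. In particular, $F(z)$ is transcendental.
\end{thm}

The hypothesis fails for only $O(n^2)$ of the $n^3$ triples in $(\frac1n\Z/\Z)^3$. It holds, for instance, whenever the denominators of $a,b,c$ are pairwise coprime and greater than $N$. Theorem \ref{values} is deduced from a statement about Jacobians.

\begin{thm}\label{main}
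There is an absolute constant $N$ with the following property. If $\gcd(A,B,C,n)=1$ and $(\frac An,\frac Bn,\frac Cn)$ is $N$-generic, then there is no $z\in\C\setminus\{0,1\}$ for which the Jacobian of $y^n=x^{A}(x-1)^{B}(x-z)^{C}$ has complex multiplication.
\end{thm}

Some planes do have to be excluded: when $B=C$, the fiber $z=-1$ is an abelian cover of the $x^2$-line branched at three points, so its Jacobian has CM. We do not compute $N$ or determine which planes are really exceptional. To our knowledge, no statement uniform in both $n$ and $z$ was known.

Our starting point is the work of Larsen, Norton and Zykoski \cite{LNZ} on lattice triangles. There, a Hodge-theoretic criterion of Mirzakhani and Wright \cite{MW} asks for a unit mod $n$ whose multiples have prescribed fractional parts. In \cite[\S7]{LNZ}, Dirichlet's theorem produces an arithmetic progression along which these fractional parts drift slowly, and the Jacobsthal function (used earlier by Puchta \cite{Pu}) shows that the progression contains a unit. We use this device to move the Galois conjugates of a character in steps much shorter than $1/p$, where $p$ is a prime of size $n^{1/10}$. This lets us change their base $p$ digits one at a time.

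The criterion that we feed into this method is $p$-adic, and its ingredients have precedents. The obstruction mod $p^2$ in \S6 is of the type introduced by Dwork and Ogus \cite{DO}, which was applied to whole families of cyclic covers in \cite{JN,Mo}; see \cite{CS} for a related obstruction on individual varieties. The use of Newton polygons to control ramified points follows Coleman \cite{Co2}, and the valuations that appear in \S5 resemble those of Gross's quasi-canonical liftings \cite{Gr}. The $p$-adic values of $F$ at CM points were studied by Beukers \cite{Be}.

We derive the criterion in \S2 and find the required units in \S3. In \S4, we state a sharper form of Theorem \ref{main} and divide its proof into two cases, according to the reduction of $z$ mod $p$. The first case occupies \S\S5--6 and the second \S7. Theorem \ref{values} is proved in \S8.

\section{Derivation of the Criterion}

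We begin with the standard description of the cohomology of a cyclic cover. Let $S$ consist of the points $x_1=0$, $x_2=1$, $x_3=z$, $x_4=\infty$ of $\PP^1$, and let
$$\T=\{\beta\in(\R/\Z)^4:\beta_1+\beta_2+\beta_3+\beta_4=0\}.$$
Fractional parts $\{\cdot\}$ and integer parts $\lfloor\cdot\rfloor$ of vectors are taken coordinatewise, and vectors in $\Z^4$ are identified with divisors supported on $S$.

Let $\alpha\in\T$ have order $n$, and assume that all $\alpha_s$ and all $\alpha_s+\alpha_{s'}$ ($s\neq s'$) are nonzero. Let $C_z$ be the smooth projective model of
$$y^n=x^{n\{\alpha_1\}}(x-1)^{n\{\alpha_2\}}(x-z)^{n\{\alpha_3\}},$$
and let $J_z$ be the part of its Jacobian on which the deck group acts through faithful characters. If $\zeta$ is a primitive $n$th root of unity, the $J_z$ form an abelian scheme $J$ over $\Z[\zeta,\frac1n,z,\frac1{z(z-1)}]$ with an action of $\Z[\zeta]$.

Put $\Gamma=\{m\alpha:m\in(\Z/n)^\times\}$. For $\beta=m\alpha$, let $L_\beta$ be the sheaf on $\PP^1$ of functions on $C_z$ which transform like $y^m$. It is a line bundle of degree $-\sum\{\beta_s\}\in\{-1,-2,-3\}$, with a logarithmic connection whose residue at $x_s$ is $\{\beta_s\}$. Write $\Omega=\Omega^1_{\PP^1}(\log S)\cong\cO(2)$. For a line bundle $L$ with logarithmic connection, let $H(L)$ be the first hypercohomology of $L\to L\otimes\Omega$. Then $H^1_{dR}(J)$ is the sum of the rank two modules $H_\beta=H(L_\beta)$ for $\beta\in\Gamma$, and the Hodge filtration is
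$$0\to\Fil_\beta=H^0(L_\beta\otimes\Omega)\to H_\beta\to H^1(L_\beta)\to0.$$

\begin{defn}
An element $\beta\in\Gamma$ is \emph{mixed} if $\sum\{\beta_s\}=2$. In this case $\Fil_\beta$ has rank one and is generated by
$$\omega_\beta=x^{\{\beta_1\}-1}(x-1)^{\{\beta_2\}-1}(x-z)^{\{\beta_3\}-1}\,dx.$$
\end{defn}

\begin{obs}\label{KS}
If $\beta$ is mixed, then $\omega_\beta$ and $\eta_\beta:=\nabla_{d/dz}\,\omega_\beta$ form a basis of $H_\beta$, in every characteristic prime to $n$.
\end{obs}

Indeed, the map $\Fil_\beta\to H^1(L_\beta)$ induced by the Gauss--Manin connection is cup product with the Kodaira--Spencer class of $(\PP^1,S)$. This class generates $H^1(\Omega^{-1})$, because $z$ is a coordinate on $\mathcal M_{0,4}$, and $L_\beta\otimes\Omega$ is trivial.

Now let $p\ge5$ be a prime not dividing $n$. Let $W$ be the ring of Witt vectors of $\overline{\mathbb F}_p$, let $K=W[\frac1p]$, and let $K'=K(\sqrt p)$, which is the only quadratic extension of $K$. Fix a field isomorphism $\C\cong\overline K$, and write $v$ for the valuation with $v(p)=1$. Let $R=W[[t]]$. We extend the Frobenius $\sigma$ of $W$ by $\sigma(t)=t^p$ and $\sigma(\sqrt p)=\sqrt p$.

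Let $z_*\ne0,1$ be a complex number. After relabeling the branch points, which permutes the coordinates of $\alpha$, we are in one of two cases.
\begin{itemize}
\item $v(z_*)=v(z_*-1)=0$. We choose $z_0\in W$ as close as possible to $z_*$, and set $z=z_0+t$.
\item $v(z_*)>0$. We set $z=t^n$.
\end{itemize}
In both cases $z_*$ corresponds to a value $t_*$ with $v(t_*)>0$, and $J$ gives an abelian scheme over $R$. This needs an explanation only in the second case. The monodromy of $H_\beta$ around $z=0$ has the distinct eigenvalues $1$ and $e^{\pm2\pi i(\beta_2+\beta_4)}$, so its order divides $n$. Hence $J$ has good reduction at the prime $(t)$ by the criterion of N\'eron--Ogg--Shafarevich. Finally, every abelian scheme on the punctured spectrum of $R$ extends over $R$ \cite{VZ}.

From now on $H_\beta$ denotes the corresponding $R$-module, and $M_\beta=H_\beta/tH_\beta$. The sum of the $M_\beta$ is the crystalline cohomology of the closed fiber. We use the following standard properties of an abelian scheme over $R$; see \cite{Ka} and \cite[\S2]{BO}.

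\begin{fact}\label{crys}
\begin{enumerate}
\item Frobenius is a horizontal $\sigma$-linear map $\varphi:H_\beta\to H_{p\beta}$. It is divisible by $p$ on $\Fil_\beta$, and $H_{p\beta}$ is spanned by $\varphi(H_\beta)$ and $p^{-1}\varphi(\Fil_\beta)$.
\item Horizontal sections converge for $v(t)>0$, and so identify the fiber of $H_\beta$ at $t_*$ with $M_\beta\otimes\overline K$. Under this identification, an endomorphism of $J_{z_*}$ acts as its reduction acts on crystalline cohomology. In particular, the action is defined over $K$ and commutes with $\varphi$.
\end{enumerate}
\end{fact}

For mixed $\beta$ and a line $e\subset M_\beta\otimes K'$, let $\lambda_e$ be a nonzero horizontal linear form on $H_\beta$ which kills $e$ at $t=0$. Put $P_e=\lambda_e(\omega_\beta)$. This is a series in $t$ with coefficients in $K'$, well defined up to a scalar.

\begin{prop}\label{criterion}
Suppose that the commutant of $\Q(\zeta)$ in $\End(J_{z_*})\otimes\Q$ is larger than $\Q(\zeta)$. Then each $M_\beta\otimes K'$ contains two distinct lines, which we call its \emph{eigenlines}, such that:
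\begin{enumerate}
\item the pair is stable under $\operatorname{Gal}(K'/K)$;
\item $\varphi$ takes the eigenlines at $\beta$ to the eigenlines at $p\beta$;
\item if $\beta$ is mixed, then $P_e(t_*)=0$ for one of the eigenlines $e$ at $\beta$.
\end{enumerate}
\end{prop}

\begin{proof}
The commutant is a semisimple $\Q(\zeta)$-algebra acting faithfully on $H^1(J_{z_*},\Q)\cong\Q(\zeta)^2$. It therefore contains an element $u$ with nonzero discriminant, and $u$ has two distinct eigenvalues on every $H_\beta$. Take the eigenlines of $u$. Then (1) and (2) follow from Fact \ref{crys}. For (3), the fiber of $\Fil_\beta$ at $t_*$ is a line preserved by $u$.
\end{proof}

\section{Preliminaries}

We will argue by contradiction with a sequence of examples.

\begin{defn}
A sequence of torsion points $\alpha\in\T$ is \emph{generic} if every nontrivial character $\chi:\T\to\R/\Z$ vanishes on only finitely many of its terms.
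\end{defn}

Through \S7, $\alpha$ runs through a generic sequence, and we freely pass to subsequences. Limits and $o(1)$ refer to this sequence, assertions are made for its sufficiently late terms, and implied constants are absolute.

\begin{obs}\label{equi}
The sets $\Gamma$ become equidistributed in $\T$. In particular, the proportion of mixed elements tends to $\frac23$.
\end{obs}

Indeed, for $\chi\neq0$ the order $m$ of $\chi(\alpha)$ tends to infinity, and the average of $e^{2\pi i\chi(\beta)}$ over $\Gamma$ is $\mu(m)/\phi(m)$. The number $\frac23$ is the probability that three independent uniform variables in $[0,1]$ have sum between $1$ and $2$. Since multiplication by $p$ permutes $\Gamma$, the observation applies equally to $p^j\beta$ for any $j\in\Z$.

\begin{lem}\label{prime}
There are primes $p\nmid n$ with $n^{1/10}\le p\le2n^{1/10}$ such that the order of $(p^{12}-1)(\alpha_s+\alpha_{s'})$ tends to infinity for all $s\ne s'$.
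\end{lem}

\begin{proof}
Let $\ell^m$ be the largest prime power dividing the order of $\alpha_s+\alpha_{s'}$, and let $Q=\ell^{\lceil m/2\rceil}$. Then $Q\to\infty$. If $p^{12}\not\equiv1$ mod $Q$, the order in question is at least $\ell^{m/2}$. So for each pair $s,s'$ we must avoid at most $24$ classes mod $Q$. Put $X=n^{1/10}$. Each class contains $o(X/\log X)$ primes in $[X,2X]$, by the Brun--Titchmarsh inequality if $Q\le X^{1/2}$ and trivially otherwise. At most ten primes in this interval divide $n$, so the prime number theorem leaves a choice of $p$.
\end{proof}

We fix such primes $p$. Recall that the Jacobsthal function $j(n)$ is the least length which forces an interval of integers to contain a unit mod $n$.

\begin{fact}\cite[Satz 4]{Kan}
If $n$ has $w$ distinct prime factors, then $j(n)\le2^w$. Hence $j(n)=n^{o(1)}$.
\end{fact}

The next lemma is our version of the argument of \cite[\S7]{LNZ}. Lengths in $\R^4$ are measured in the sup norm.

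\begin{lem}\label{line}
There is a unit vector $\mathbf w\in\R^4$ with coordinate sum zero such that, for every $\beta\in\Gamma$, the set $\{\tau\in\R:\beta+\tau\mathbf w\in\Gamma\}$ has gaps at most $n^{-1/4}$.
\end{lem}

\begin{proof}
Let $Q=\lfloor n^{1/3}\rfloor-1$. By Dirichlet's theorem, there is $1\le d\le Q^3$ such that $d\alpha_1,d\alpha_2,d\alpha_3$ are within $1/Q$ of integers. So $d\alpha$ has a representative $\mathbf d\in\R^4$ with sum zero and $|\mathbf d|\le3/Q$. It is nonzero because $d<n$. If $\beta=m\alpha\in\Gamma$, then $\beta+k\mathbf d=(m+kd)\alpha$. A prime dividing both $n$ and $d$ never divides $m+kd$. Modulo the product of the other primes dividing $n$, we have $m+kd\equiv d(k+md^{-1})$. Hence any $j(n)$ consecutive values of $k$ include one for which $m+kd$ is a unit. Take $\mathbf w=\mathbf d/|\mathbf d|$; the gaps are at most $3j(n)/Q\le n^{-1/4}$.
\end{proof}

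We call an integral linear form on $\Z^4$ \emph{small} if its coefficients are at most $100$ in absolute value and are not all equal. Such a form defines a nontrivial character of $\T$.

\begin{prop}\label{path}
There are mixed elements $\beta^{1},\dots,\beta^{25}$ of $\Gamma$ whose digit vectors $\lfloor p\{\beta^{i}\}\rfloor$ have the following properties.
\begin{enumerate}
\item Consecutive vectors differ by $\pm1$ in exactly one coordinate, and each coordinate is monotone in $i$.
\item If $D\in\Z^4$ is within distance $100$ of the first vector, then $0<D_s<p$ for all $s$, and $\chi(D)\not\equiv0$ mod $p$ for every small form $\chi$.
\end{enumerate}
Moreover, $p\beta^{i}$ is mixed for exactly every second value of $i$.
\end{prop}

\begin{proof}
We may assume that the vectors $\mathbf w$ of Lemma \ref{line} converge to $\mathbf w_\infty$. The set of $\xi\in\T$ for which the segment $\xi+[0,30]\mathbf w_\infty$ contains a point with two vanishing coordinates is compact and has measure zero. So is the union of the kernels of the small forms. By Observation \ref{equi}, applied to $\beta$ and to $p\beta$, there are a fixed $\delta>0$ and a mixed $\beta\in\Gamma$ with these two properties:
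\begin{itemize}
\item $\chi(\beta)$ has distance at least $\delta$ from $0$ for every small form $\chi$;
\item no point of the segment $p\{\beta\}+[0,30]\mathbf w$ has two coordinates within $\delta$ of integers.
\end{itemize}
List the elements $\beta'=\beta+\tau\mathbf w\in\Gamma$ with $0\le\tau\le30/p$ in order of increasing $\tau$. The coordinates are small forms, so $\{\beta'\}=\{\beta\}+\tau\mathbf w$ and each $\beta'$ is mixed. The points $p\{\beta'\}$ move along the segment in steps of size at most $pn^{-1/4}=o(1)$. Thus at most one coordinate of their integer part changes at each step, and there are at least $28$ changes in all. Choosing one $\beta'$ for each of the first $25$ integer parts gives (1). For (2), note that $D/p=\{\beta\}+O(1/p)$.

Finally, $\sum_s\{p\beta^i_s\}=2p-\sum_s\lfloor p\{\beta_s^i\}\rfloor$ lies in $\{1,2,3\}$ and changes by $\pm1$ with $i$. It therefore equals $2$ every second time.
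\end{proof}

\section{Proof Outline}

We will prove the following sharper form of Theorem \ref{main}.

\begin{thm}\label{maintwo}
There is an absolute constant $N$ such that, if $(\alpha_1,\alpha_2,\alpha_3)$ is $N$-generic, then for every $z\in\C\setminus\{0,1\}$:
\begin{enumerate}
\item the commutant of $\Q(\zeta)$ in $\End(J_z)\otimes\Q$ is $\Q(\zeta)$;
\item the Mumford--Tate group of $J_z$ acts irreducibly on each eigenspace $H_\beta\subset H^1(J_z,\C)$;
\item $J_z$ has no nonzero isogeny factor with CM.
\end{enumerate}
\end{thm}

Part (1) implies the rest. The complexified commutant is the product over $\beta$ of the commutants of the Mumford--Tate group in $\End(H_\beta)$, and this group is reductive, which gives (2). A CM factor would contribute one-dimensional constituents to $H^1(J_z,\C)$, which gives (3).

If (1) fails for every $N$, we obtain a generic sequence of $\alpha$ together with points $z_*$ to which Proposition \ref{criterion} applies. We assume this in \S\S5--7, with $p$ as in Lemma \ref{prime}. Nothing is known about the degree or the height of $z_*$, so it may be highly ramified at $p$ or have bad reduction there.

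In \S5, we suppose that $v(z_*)=v(z_*-1)=0$. We follow the zero $t_*$ backwards under Frobenius and show that, whatever its valuation, the Hodge line mod $p$ must be one of two lines determined by Frobenius. In \S6, we see that these two lines do not depend on $\beta$, whereas the elements of Proposition \ref{path} give at least three different Hodge lines.

In \S7, we suppose that $v(z_*)>0$. Here $P_e$ is a combination of two hypergeometric series, and we show directly that condition (3) of Proposition \ref{criterion} fails for some $\beta$.

\section{The case $v(z_*)=v(z_*-1)=0$, part 1}

Here $z=z_0+t$, and we put $\eps=v(t_*)\in(0,\infty]$. For a series $P=\sum d_kt^k$ converging on the open unit disc and $\delta>0$, let $v_\delta(P)=\min(v(d_k)+k\delta)$, and call a term \emph{dominant} if it attains the minimum. By the theory of Newton polygons, $P$ has a zero of valuation $\delta$ exactly when it has at least two dominant terms.

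For a line $e$ at a mixed $\beta$, we have $P_e'=\lambda_e(\eta_\beta)$. We set
$$\nu(e)=v\big(P_e(0)/P_e'(0)\big)\in\tfrac12\Z\cup\{\pm\infty\}.$$
By Observation \ref{KS}, $P_e''$ is an $R$-linear combination of $P_e$ and $P_e'$. So if $P_e=\sum d_kt^k$ is scaled to have $\min(v(d_0),v(d_1))=0$, then
\begin{equation}\label{factorial}
v(d_k)\ge-v(k!)\ge-\frac{k-1}{p-1}\qquad(k\ge1).
\end{equation}
For $\delta>\frac1{p-1}$, it follows that only $d_0$ and $d_1t$ can be dominant.

\begin{obs}\label{near}
The series $P_e$ has at most one zero of valuation $\ge\frac12$. Such a zero lies in $K'$ and has valuation $\nu(e)$.
\end{obs}

For mixed $\beta$, let $m\ge1$ be least such that $\tilde\beta=p^{-m}\beta$ is mixed. We call $\tilde\beta$ the \emph{predecessor} of $\beta$, and write $q=p^m$. Taking predecessors permutes the mixed elements. At an element which is not mixed, either $\varphi$ or $\varphi/p$ takes bases to bases, by Fact \ref{crys}. So after dividing $\varphi^m$ by a power of $p$, we obtain a horizontal map $\Phi:H_{\tilde\beta}\to H_\beta$ for which $p^{-1}\Phi\omega_{\tilde\beta}$ and $\Phi\eta_{\tilde\beta}$ form a basis. Write
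\begin{equation}\label{fg}
\omega_\beta=f\cdot p^{-1}\Phi\omega_{\tilde\beta}+g\cdot\Phi\eta_{\tilde\beta},\qquad f=\sum f_kt^k,\quad g=\sum g_kt^k\in R.
\end{equation}
The covariant derivatives of the two basis vectors are divisible by $t^{q-1}$. Observation \ref{KS} therefore shows that
\begin{equation}\label{det}
f_0g_1-f_1g_0\in W^\times.
\end{equation}

Let $\tilde e$ be a line at $\tilde\beta$, and let $e=\Phi\tilde e$. Let $\tilde P=\sum d_kt^k$ be $P_{\tilde e}$ with $\sigma^m$ applied to its coefficients, scaled so that $\min(v(d_0),v(d_1))=0$. Applying $\lambda_e$ to \eqref{fg} gives, for a suitable scaling of $P_e$,
\begin{equation}\label{rec}
pP_e(t)=f(t)\tilde P(t^q)+pg(t)\tilde P'(t^q).
\end{equation}
In particular,
\begin{equation}\label{init}
p\big(P_e(0),P_e'(0)\big)=d_0(f_0,f_1)+pd_1(g_0,g_1).
\end{equation}

\begin{lem}\label{transfer}
Suppose that $P_e$ has a zero of valuation $\delta<\frac12$. Then one of the following holds:
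\begin{enumerate}
\item $(q+1)\delta<1$, and $P_{\tilde e}$ has a zero of valuation $q\delta$;
\item $\delta=1/(q\pm1)$;
\item $\delta=1/q$, the coefficient $f_0$ is a unit, $\nu(\tilde e)\ge1$ and $\nu(e)\le0$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{det}, the reduction of $f$ vanishes at $t=0$ to order $i\in\{0,1\}$. So $f$ has a single dominant term, and $v_\delta(f)=i\delta$.

Suppose first that $(q+1)\delta<1$. The second summand of \eqref{rec} has
$$v_\delta\ge1+v_{q\delta}(\tilde P)-q\delta>\delta+v_{q\delta}(\tilde P),$$
so the dominant terms of $pP_e$ come from $f(t)\tilde P(t^q)$. Hence $\tilde P$ has at least two dominant terms at $q\delta$, which is (1).

Now suppose that $(q+1)\delta\ge1$, so that $q\delta>\frac12$. If $v(d_0)\le\frac12$, then $d_0$ is the only dominant term of $\tilde P(t^q)$. The first summand of \eqref{rec} then has a single dominant term, with $v_\delta<1$, and $P_e$ has no zero of valuation $\delta$. So $v(d_0)\ge1$, and we may take $d_1=1$. Put $G=g+(d_0/p)f$, and rewrite \eqref{rec} as
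$$pP_e=pG+f\cdot\big(\tilde P(t^q)-d_0\big)+pg\cdot\big(\tilde P'(t^q)-1\big).$$
By \eqref{det}, the reduction of $G$ vanishes at $t=0$ to order $i'\in\{0,1\}$, and $i,i'$ are not both $1$. By \eqref{factorial} and $\delta<\frac12$, each of the first two summands has a single dominant term, with $v_\delta$ equal to $1+i'\delta$ and $(q+i)\delta$ respectively. The third has $v_\delta\ge1+q\delta$. A zero of valuation $\delta$ thus forces $1+i'\delta=(q+i)\delta$. If $i\ne i'$, this is (2). If $i=i'=0$, then $f_0$ and $P_e(0)=G(0)$ are units and $P_e'(0)=G'(0)$ is integral, which is (3).
\end{proof}

\begin{prop}\label{two}
For every mixed $\beta$, we have $f_0g_0\equiv0$ mod $p$.
\end{prop}

\begin{proof}
We first prove that either $\eps=\infty$, or
\begin{itemize}
\item[$(*)$] there is a positive $\nu_0\in\frac12+\Z$ such that every mixed element has an eigenline with $\nu=\nu_0$.
\end{itemize}
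If $\frac12\le\eps<\infty$, then $t_*\in K'$ by Observation \ref{near}. As $z_0$ is a closest point of $W$ to $z_*$, we have $\eps\in\frac12+\Z$, and $(*)$ holds with $\nu_0=\eps$.

Suppose $\eps<\frac12$. Start from any mixed $\beta$ and an eigenline with $P_e(t_*)=0$. Apply Lemma \ref{transfer} repeatedly, stopping when alternative (2) or (3) occurs or when the valuation of the zero reaches $[\frac12,1)$. In the last event that valuation is $\frac12$, by Observation \ref{near}. We obtain $0\le j<k$ such that $p^{-j}\beta$ is mixed with predecessor $p^{-k}\beta$, and one of the following holds:
\begin{itemize}
\item[(a)] $1/\eps=p^k\pm p^j$;
\item[(b)] $1/\eps=p^k$, and alternative (3) holds for an eigenline at $p^{-j}\beta$;
\item[(c)] $1/\eps=2p^k$, and an eigenline at $p^{-k}\beta$ has $\nu=\frac12$.
\end{itemize}
Since $p\ge5$, the number $\eps$ determines which of these occurs, the value of $k$, and in (a) also the value of $j$. So these data do not depend on $\beta$, and the injection $\beta\mapsto p^{-k}\beta$ permutes the mixed elements.

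In (a), it follows that $q=p^{k-j}$ for every mixed element. This is impossible, because Proposition \ref{path} gives a mixed $\beta$ with $p\beta$ mixed and another with $p\beta$ not mixed.

In (b), it follows that at every mixed element, $f_0$ is a unit and some eigenline $e$ has $\nu(\tilde e)\ge1$ and $\nu(e)\le0$. So every mixed element has one eigenline with $\nu\ge1$ and one with $\nu\le0$, and $\Phi$ takes the former to a line with $\nu\le0$. By \eqref{init}, $\Phi$ also takes the latter to a line with $\nu\le0$, since $d_0$ and $f_0$ are then units. The next mixed element thus has no eigenline with $\nu\ge1$, a contradiction.

In (c), we get $(*)$ with $\nu_0=\frac12$. This proves the claim.

Assume $(*)$. A line with $\nu=\nu_0$ is not defined over $K$, so the two eigenlines are conjugate and both have $\nu=\nu_0$. By \eqref{init}, the reduction of the point $(P_e(0):P_e'(0))$ is $(f_0:f_1)$ if $\nu_0<1$, and $(g_0:g_1)$ if $\nu_0>1$. As $\nu(e)>0$, we get $f_0g_0\equiv0$.

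Finally, assume $\eps=\infty$. Every mixed $\beta$ then has an eigenline with $\nu=\infty$, and both eigenlines are defined over $K$. Let $\kappa(\beta)\ge0$ be the valuation of the determinant of primitive vectors spanning them. By \eqref{det} and \eqref{init}, $\kappa(\beta)=\max(\kappa(\tilde\beta)-1,0)$. Since taking predecessors permutes a finite set, $\kappa$ vanishes identically. So for each eigenline at $\tilde\beta$, the coefficient $d_0$ is either zero or a unit. For one of them $P_e(0)=0$, and \eqref{init} gives $g_0=0$ or $f_0\equiv0$.
\end{proof}

\section{The case $v(z_*)=v(z_*-1)=0$, part 2}

We now work on the fiber $t=0$ and reduce mod $p$. Let $L=\cO(-2)$ on $\PP^1$ over $\overline{\mathbb F}_p$, and give $L^p$ the connection for which $p$th powers are horizontal. For $D\in\Z^4$, it extends to a logarithmic connection on $L^p(D)$ with residue $-D_s$ at $x_s$. If $0\le D_s<p$ for all $s$, then
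$$H(L^p)\to H(L^p(D))$$
is an isomorphism. Indeed, the quotient complex is built from one-dimensional pieces whose differentials are the nonzero residues $-1,\dots,-D_s$. We identify all these spaces with $H(L^p)$. If moreover $\sum D_s=2p-2$, let $\ell(D)\subset H(L^p)$ be the line $H^0(L^p(D)\otimes\Omega)$.

If $\beta$ is mixed, then $L_\beta\cong L$, and the $p$th power map on $C_{z_0}$ mod $p$ identifies $L_{p\beta}$, with its connection, with $L^p(D)$ for $D=\lfloor p\{\beta\}\rfloor$. Hence $M_{p\beta}/p\cong H(L^p)$, canonically up to a scalar. When $p\beta$ is also mixed, its Hodge line is $\ell(D)$.

\begin{lem}\label{DI}
The two lines in $H(L^p)$ spanned by $\varphi(\eta_\beta)$ and $p^{-1}\varphi(\omega_\beta)$ do not depend on the mixed element $\beta$.
\end{lem}

\begin{proof}
We compute as in \cite{DI}. Cover $\PP^1_W$ by two affine open sets whose intersection misses $S$. On their $p$-adic completions choose lifts $\sigma_0,\sigma_1$ of Frobenius with $\sigma_i^*S=pS$. Since $C_{z_0}$ is a Kummer cover of degree prime to $p$ branched along $S$, these extend uniquely to lifts of Frobenius on the preimages, commuting with the deck group. Crystalline Frobenius acts on \v Cech--de Rham cocycles by
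$$(u,\omega_0,\omega_1)\mapsto(\sigma_0^*u+T\omega_1,\ \sigma_0^*\omega_0,\ \sigma_1^*\omega_1),$$
where
$$T(w\,dx)=\sum_{k\ge1}\sigma_0^*\Big(\frac{d^{k-1}w}{dx^{k-1}}\Big)\frac{(\sigma_1^*x-\sigma_0^*x)^k}{k!}.$$
So $\varphi(\eta_\beta)$ is congruent mod $p$ to $(u^p,0,0)$, where $u$ represents a generator of $H^1(L)$. For $\omega_\beta$ we have $u=0$. If $w$ and $\theta$ are local sections of $L_\beta$ and $\Omega$, then mod $p$
$$p^{-1}\sigma_i^*(w\theta)\equiv w^p\cdot p^{-1}\sigma_i^*\theta,\qquad p^{-1}T(w\,dx)\equiv w^p\cdot p^{-1}(\sigma_1^*x-\sigma_0^*x).$$
Both cocycles thus take values in $L^p$. Their classes depend only on the $\sigma_i$ and on generators of the one-dimensional spaces $H^1(L)$ and $H^0(L\otimes\Omega)$.
\end{proof}

\begin{prop}\label{good}
The case $v(z_*)=v(z_*-1)=0$ does not occur.
\end{prop}

\begin{proof}
Among the $\beta^i$ of Proposition \ref{path}, take the first twelve for which $p\beta^i$ is mixed, and call their digit vectors $D^1,\dots,D^{12}$. Then
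$$D^{i+1}=D^i+s_i-s_i',$$
where the points $s_i$ and $s_i'$ are drawn from two disjoint subsets of $S$. By \eqref{fg}, Proposition \ref{two} and Lemma \ref{DI}, the lines $\ell(D^i)$ take at most two values.

The bundle $L^p(D^i+s_i)$ has degree $-1$, so its logarithmic forms inject into $H(L^p)$. The lines $\ell(D^i)$ and $\ell(D^{i+1})$ come from the forms vanishing at $s_i$ and at $s_i'$, and are therefore distinct. Consequently $\ell(D^i)=\ell(D^{i+2})$ for $1\le i\le10$.

Put $E_i=s_i+s_{i+1}$, $E_i'=s_i'+s_{i+1}'$ and $\hat D^i=D^i+E_i=D^{i+2}+E_i'$. The bundle $L^p(\hat D^i)$ is trivial. Taking residues identifies its logarithmic forms with the vectors of sum zero in $\overline{\mathbb F}_p^{\,4}$, and the kernel of the map from these forms to $H(L^p)$ is spanned by $\nabla1=-\hat D^i$. For an effective divisor $E$ of degree two, let $\theta_E$ be a section of $\Omega$ with divisor $E$. The equality $\ell(D^i)=\ell(D^{i+2})$ now says that
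\begin{equation}\label{plane}
\hat D^i \bmod p\ \in\ \operatorname{span}(\theta_{E_i},\theta_{E_i'}).
\end{equation}

There are at most nine possibilities for $(E_i,E_i')$, so some pair $(E,E')$ occurs for two indices $i<j\le10$. The plane in \eqref{plane} then contains both $D=\hat D^i$ and
$$h=\hat D^j-\hat D^i=(s_{i+2}+\dots+s_{j+1})-(s_i'+\dots+s_{j-1}').$$
The coordinates of $h$ have sum zero and absolute value at most $9$. Also, $h$ is positive at a point of $E$ and negative at a point of $E'$. We use this to find a small form which vanishes on $D$ mod $p$.
\begin{itemize}
\item One of $E,E'$ is a sum $x_s+x_{s'}$ of distinct points. The corresponding $\theta$ has zero residue at both, while $h$ does not vanish at both. So $\theta$ and $h$ span the plane, and $h_sD_{s'}-h_{s'}D_s\equiv0$.
\item Both $E$ and $E'$ are double points. After a change of coordinate and of labels, they are supported at $x_1=0$ and $x_4=\infty$. The plane consists of the forms $Q(x)\,dx/x(x-1)(x-z)$ with $Q$ in the span of $1$ and $x^2$. In terms of residues $r_s$, its equation is $(r_1+r_2)z+(r_1+r_3)=0$. Eliminating $z$ gives
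$$(h_1+h_2)(D_1+D_3)-(h_1+h_3)(D_1+D_2)\equiv0.$$
This form is nonzero, since $h_1+h_2=h_1+h_3=0$ would imply $h_4=h_1$, whereas $h_1>0>h_4$. It does not involve $D_4$, so it is small.
\end{itemize}
Either conclusion contradicts Proposition \ref{path}(2).
\end{proof}

\section{The case $v(z_*)>0$}

Here $z=t^n$, and we put $\eps=v(z_*)\in(0,\infty)$. Write $\chi(\beta)=\beta_2+\beta_4$. For mixed $\beta$, let $c=\{\beta_2\}+\{\beta_4\}$, which is not an integer. By Euler's integral formula, $\omega_\beta$ satisfies the hypergeometric equation whose solutions are spanned by $F_1$ and $z^{1-c}F_2$, where
$$F_1=F(1-\{\beta_3\},\{\beta_4\};c;z),\qquad F_2=F(\{\beta_1\},1-\{\beta_2\};2-c;z).$$
Thus each $P_e$ is a nonzero $K'$-linear combination of $F_1$ and $t^{n(1-c)}F_2$. All six parameters lie in $\frac1n\Z\cap(0,2)$, and each is congruent mod $\Z$ to some $\pm\beta_s$ or to $\pm\chi(\beta)$.

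Call $\beta\in\Gamma$ \emph{safe} if $\beta_1,\dots,\beta_4$ and $\chi(\beta)$ all have distance at least $\frac1{1000}$ from $0$. The proportion of unsafe elements is at most $\frac1{100}+o(1)$. Let $r\ge0$ be the least integer with $p^r\eps\ge p^{-1/2}$.

\begin{lem}\label{newton}
Let $\beta$ be mixed with $p^{-r-1}\beta$ safe. Let $F(a',b';c';z)=\sum A_kz^k$ be $F_1$ or $F_2$, and suppose that $k$ minimizes $v(A_k)+k\eps$. Then $k<p^r$. If moreover $r\ge1$ and $p^{-r}\beta$ is safe, then either $k\eps<p^{-1/2}$, or
$$k\eps\le1+p^{-1/2}\quad\text{and}\quad k\eps=p^r\eps\,\{p^{-r}c'\}+O(p^{-1/2}).$$
Here $p^{-r}c'$ is computed in $\frac1n\Z/\Z$.
\end{lem}

\begin{proof}
For $x\in\Z_p$, let $[x]_j\in[0,p^j)$ be its residue mod $p^j$. Counting multiples of $p^j$ in the Pochhammer symbols, as in \cite{Ch}, gives $v(A_k)=\sum_{j\ge1}\Delta_j(k)$, where
$$\Delta_j(k)=\mathbf 1_{[k]_j>[-a']_j}+\mathbf 1_{[k]_j>[-b']_j}-\mathbf 1_{[k]_j>[-c']_j}.$$
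For a parameter $x$, the number $(x+[-x]_j)/p^j$ lies in $\frac1n\Z\cap(0,1+p^{-j})$ and represents $p^{-j}x$. So we always have $[-x]_j\ge p^j/n-2$, and $[-x]_j=p^j\{p^{-j}x\}-x$ if $p^{-j}\beta$ is safe. As $[-x]_j$ is nondecreasing in $j$, the functions $\Delta_j$ with $j>r$ vanish on $[0,p^{r+1}/2000]$.

Suppose $k=mp^r$ with $m\ge1$ real, and compare $k$ with $k'=[k]_r$. We have $\Delta_j(k)=\Delta_j(k')$ for $j\le r$, and $\Delta_j(k')=0$ for $j>r$. If $m\le p/2000$, then $v(A_k)=v(A_{k'})$. Otherwise, $\Delta_j(k)=-1$ requires $p^j<n(k+2)$. Since $n\le p^{10}$, we get
$$v(A_{k'})-v(A_k)\le11+\log_pm<(m-1)p^{-1/2}\le(k-k')\eps.$$
In both cases $k$ is not a minimizer. So $k<p^r$.

Now let $r\ge1$, so that $p^{r-1}\eps<p^{-1/2}$, and suppose $k\ge p^{r-1}$. Subtracting a multiple of $p^{r-1}$ from $k$ affects only $\Delta_r$, and raises it by at most $1$. Comparison with $[k]_{r-1}$ therefore gives $k\eps\le1+p^{-1/2}$. Comparison with $k-p^{r-1}$ gives $\Delta_r(k)<\Delta_r(k-p^{r-1})$, whence $k-p^{r-1}\le[-c']_r<k$. This is the last assertion.
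\end{proof}

\begin{prop}\label{shallow}
The case $0<v(z_*)<p^{-1/2}$ does not occur.
\end{prop}

\begin{proof}
Here $r\ge1$. More than half of the $\beta\in\Gamma$ are mixed with $p^{-r}\beta$ and $p^{-r-1}\beta$ safe. Take such a $\beta$, and put $x=\{p^{-r}\chi(\beta)\}$ and $\Lambda=p^r\eps$.

Some $P_e$ vanishes at $t_*$, so it has two terms of minimal valuation there. No power of $z$ occurs in both $F_1$ and $z^{1-c}F_2$, so each of these terms is a minimizer within its own series. Let $k\ne k'$ be their exponents as powers of $z$. The coefficients lie in $K'$, so $|k-k'|\eps$ is a nonzero element of $\frac12\Z$.

On the other hand, $|1-c|\eps<p^{-1/2}$. By Lemma \ref{newton}, up to errors $O(p^{-1/2})$, each of $k\eps$ and $k'\eps$ lies in $[0,1]$ and equals $0$, $\Lambda x$ or $\Lambda(1-x)$. Hence one of
$$\Lambda x,\qquad\Lambda(1-x),\qquad\Lambda|1-2x|$$
is within $O(p^{-1/2})$ of $\frac12$ or $1$. This forces $\Lambda\ge\frac14$, and confines $x$ to eight intervals of length $O(p^{-1/2})$ which do not depend on $\beta$. By Observation \ref{equi}, only a proportion $o(1)$ of $\Gamma$ satisfies this condition, a contradiction.
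\end{proof}

\begin{prop}\label{deep}
The case $v(z_*)\ge p^{-1/2}$ does not occur.
\end{prop}

\begin{proof}
Here $r=0$. The substitution $t\mapsto\zeta t$ lifts to the abelian scheme over $R$ and induces an automorphism $\tau$ of the fiber $t=0$, which acts on $M_\beta$ as the local monodromy. Its two eigenvalues are distinct $n$th roots of unity, so $M_\beta$ has a $W$-basis of eigenvectors. Let $\lambda_1,\lambda_2$ be the dual basis, extended horizontally. For a line $e\subset M_\beta\otimes K'$, put
$$\mu(e)=\big|v\big(\lambda_2(e)/\lambda_1(e)\big)\big|\in\tfrac12\Z\cup\{\infty\}.$$
Frobenius commutes with $\tau$. By Fact \ref{crys}, its matrix in these bases therefore has just two nonzero entries, each of valuation $0$ or $1$. So applying $\varphi$ changes $\mu$ by at most $1$.

Call $\beta$ \emph{good} if it is mixed and $p^{-1}\beta$ is safe. For good $\beta$, put $\vartheta(\beta)=|1-c|$. We claim that
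\begin{equation}\label{theta}
\vartheta(\beta)\eps\in\tfrac12\Z,\quad\text{and}\quad|\vartheta(\beta)\eps-\mu(e)|\le10\ \text{ for an eigenline $e$ at $\beta$.}
\end{equation}
The Hodge line at $t=0$ is stable under $\tau$, so we may assume that it is killed by $\lambda_2$. The series $\lambda_i(\omega_\beta)$ are eigenfunctions of $t\mapsto\zeta t$, so they are multiples of $F_1$ and $z^{1-c}F_2$ in some order. Their ratio vanishes at $t=0$, and thus has the form
$$\pi=\lambda_2(\omega_\beta)/\lambda_1(\omega_\beta)=C\,t^{k}(F_2/F_1)^{\pm1},\qquad k=n\vartheta(\beta),\quad C\in K^\times.$$
To find $v(C)$, choose an $R$-basis $\omega,\eta$ of $H_\beta$ with $\omega\in\Fil_\beta$, and write $\nabla_{d/dt}\,\omega\equiv\kappa\eta$ mod $\omega$. By Observation \ref{KS}, $\kappa\in R$ is invertible in $R[\frac1t]$, so it is a unit times a power of $t$. We have
$$\frac{d\pi}{dt}=\kappa\cdot\frac{\lambda_1(\omega)\lambda_2(\eta)-\lambda_2(\omega)\lambda_1(\eta)}{\lambda_1(\omega)^2},$$
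and the fraction takes a unit value at $t=0$. So $kC$ is a unit, and $0\le-v(C)\le\log_pn\le10$. By Lemma \ref{newton}, $F_1(z_*)$ and $F_2(z_*)$ are units. Hence $v(\pi(t_*))=\vartheta(\beta)\eps+v(C)$. The Hodge line at $t_*$ is an eigenline, and \eqref{theta} follows.

On average over $\beta\in\Gamma$, more than $\frac52$ of the four elements $\beta,p\beta,p^2\beta,p^3\beta$ are good. So for at least a quarter of all $\beta$, three of them are good. For two of these three, say $p^i\beta$ and $p^j\beta$ with $i<j$, the eigenlines in \eqref{theta} correspond under $\varphi^{j-i}$. Then
$$\big(\vartheta(p^i\beta)-\vartheta(p^j\beta)\big)\eps\in\tfrac12\Z\cap[-23,23].$$
Since $\vartheta\equiv\pm\chi$ mod $\Z$, one of the elements $(p^j\pm p^i)\chi(\beta)$ lies in a subset of $\R/\Z$ which has bounded size and does not depend on $\beta$. But $p^{j-i}\pm1$ divides $p^{12}-1$, so by Lemma \ref{prime} the order of $(p^j\pm p^i)\chi(\alpha)$ tends to infinity. The condition can therefore hold only for a proportion $o(1)$ of $\Gamma$, a contradiction.
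\end{proof}

Propositions \ref{good}, \ref{shallow} and \ref{deep} cover all cases. This proves Theorem \ref{maintwo}, and with it Theorem \ref{main}.

\section{Values of the hypergeometric function}

The passage from Theorem \ref{maintwo} to Theorem \ref{values} follows Wolfart \cite{Wo}. We use W\"ustholz's analytic subgroup theorem in the following form.

\begin{fact}\label{Wus}\cite[Chapter 9]{HW}
Let $X$ be an abelian variety over $\overline\Q$, let $\xi\in H^1_{dR}(X/\overline\Q)$, and let $\gamma\in H_1(X(\C),\Q)$. If $\int_\gamma\xi=0$, then there is an abelian subvariety $Y\subset X$ such that $\gamma\in H_1(Y(\C),\Q)$ and $\xi|_Y=0$.
\end{fact}

\begin{proof}[Proof of Theorem \ref{values}]
Let $N$ be as in Theorem \ref{maintwo}, and let $(a,b,c)$ be $2N$-generic. Then Theorem \ref{maintwo} applies to $\alpha=(a-c,\,c-b,\,-a,\,b)$. Euler's formula reads
$$F(a,b;c;z)=\int_\gamma\xi\Big/\int_{\gamma_0}\xi_0,\qquad \xi=x^{a-c}(x-1)^{c-b-1}(x-z)^{-a}\,dx.$$
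Here $\gamma$ is a lift to $C_z$ of a Pochhammer loop around $1$ and $\infty$, transported according to the branch of $F$. The pair $\xi_0,\gamma_0$ is obtained by setting $z=0$. It lives on a quotient of a Fermat curve, whose Jacobian $J'$ has CM. No exponent is an integer, so $\xi$ and $\xi_0$ have no residues.

For algebraic $z\ne0,1$, the forms $\xi$ and $\partial_z\xi$ define classes in $H_\alpha$ over $\overline\Q$. These classes are independent. Indeed, the hypergeometric equation is irreducible, because $a,b,c-a,c-b\notin\Z$. So the periods of $\xi$ span its solutions, and their Wronskian does not vanish at $z$.

Suppose that $r_0+r_1F(z)+r_2F'(z)=0$ with $r_i\in\overline\Q$ not all zero. Then $\xi_1=r_1\xi+r_2\partial_z\xi$ is a nonzero class in $H_\alpha$. Project $\gamma$ to $H_1(J_z,\Q)$, and apply Fact \ref{Wus} to $J_z\times J'$, the class $(\xi_1,r_0\xi_0)$ and the cycle $(\gamma,\gamma_0)$. By Theorem \ref{maintwo}(3), $J_z$ and $J'$ have no common isogeny factor, so the resulting subvariety is a product $Y\times Y'$. Thus $\gamma\in H_1(Y,\Q)$ and $\xi_1|_Y=0$.

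The kernel of $H_\alpha\to H^1(Y,\C)$ is nonzero and stable under the Mumford--Tate group of $J_z$. By Theorem \ref{maintwo}(2), it is all of $H_\alpha$. Hence $F(z)=F'(z)=0$, which is impossible for a nonzero solution of a second order equation at an ordinary point.
\end{proof}

\end{document}
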